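# Uniqueness in law for reflecting diffusions with corners and for diffusions with piecewise continuous coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and uniqueness in law for obliquely reflecting diffusions with variable coefficients in piecewise $C^1$ domains of any dimension. We assume that no two faces are tangent and that the Dai–Williams (completely-$\mathcal S$) condition holds at each boundary point. The diffusion matrix may also jump across finitely many $C^1$ hypersurfaces in arbitrary position. In particular, the Bass–Pardoux theorem extends from piecewise constant to piecewise continuous coefficients. The proof turns the reverse ergodic theorem for killed Markov chains into a regularity estimate along edges of any dimension.

## 1. Introduction

### 1.1 Previous results

**Reflection.** For constant coefficients, Taylor and Williams [TW] proved that reflecting Brownian motion in an orthant is well posed if the reflection matrix is completely-$\mathcal S$. The condition is necessary [RW]. Dai and Williams [DW] treated convex polyhedra.

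For variable coefficients and curved faces in general dimension, the best uniqueness theorem is that of Dupuis and Ishii [DI]. It gives pathwise uniqueness under a strictly stronger geometric condition. Under conditions of completely-$\mathcal S$ type, Kang and Ramanan [KR] proved that the usual formulations are equivalent. Costantini and Kurtz [CK1] proved existence, "leaving the question of uniqueness" [CK3, Introduction]. They later proved uniqueness for domains with one singular point [CK2] and in dimension two [CK3]. Costantini [C] treated the vertex of a piecewise smooth cone, assuming a Dupuis–Ishii condition along its edges.

**Discontinuous coefficients.** For $d\ge3$, the martingale problem for a uniformly elliptic matrix $a$ is well posed if $a$ is continuous [SV], but not in general if $a$ is only measurable [N]. Bass and Pardoux [BP] proved uniqueness when $a$ is *constant* on each of finitely many polyhedra. Work on rank-based systems still relies on this theorem; see for example [GK]. Other results cover very small discontinuity sets [CEF, Sa], jumps across one hyperplane or irregularity in one direction [G, KK], and some further special structures [Kr2].

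To my knowledge, two problems have remained open for $d\ge3$: uniqueness for variable coefficients under the Dai–Williams condition, and uniqueness for piecewise continuous $a$ with intersecting interfaces. We solve both.

### 1.2 The result

Let $\mathsf I=\mathsf W\sqcup\mathsf J$ be a finite set, indexing *walls* and *interfaces* respectively. Let $\phi_i\in C^1(\mathbb R^d)$ and $n_i=\nabla\phi_i$. Put
$$G=\{x:\phi_i(x)\ge0\ \ \forall i\in\mathsf W\},\qquad I(x)=\{i\in\mathsf I:\phi_i(x)=0\},\qquad W(x)=I(x)\cap\mathsf W,$$
$$K(x)=\{z:n_i(x)\cdot z\ge0\ \ \forall i\in W(x)\}.$$
A square matrix is an $\mathcal S$-matrix if it maps some vector with positive entries to a vector with positive entries. It is completely-$\mathcal S$ if all its principal submatrices are $\mathcal S$-matrices. We assume the following.

**(H1)** For $x\in G$, $n_i(x)\neq0$ for all $i\in I(x)$, and no two of the vectors $n_i(x)$, $i\in W(x)$, are parallel.

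**(H2)** The reflection fields $g_i:\mathbb R^d\to\mathbb R^d$, $i\in\mathsf W$, are locally Hölder. Whenever $x\in G$, $z\in K(x)$ and $J=\{i\in W(x):n_i(x)\cdot z=0\}\ne\emptyset$, the matrix $(n_i(x)\cdot g_j(x))_{i,j\in J}$ and its transpose are $\mathcal S$-matrices.

**(H3)** The drift $b$ is Borel and locally bounded. For each $s\in\{+,-\}^{\mathsf J}$ there is a continuous field $a_s$ of symmetric positive definite matrices, and $a(x)=a_{s(x)}(x)$, where $s_j(x)=+$ exactly when $\phi_j(x)\ge0$.

The matrix condition in (H2) is the Dai–Williams condition for each tangent cone. Interfaces may meet each other and the walls in any way, including tangentially.

For an open set $U$ let $\tau_U=\inf\{t:X_t\notin U\}$. A *solution from $x$, stopped on leaving $U$*, is a continuous adapted pair $(X,Y)$, constant after $\tau_U$, such that $X$ takes values in $G$ and, for $t\le\tau_U$,
$$X_t=x+M_t+\int_0^tb(X_s)\,ds+\sum_{i\in\mathsf W}\int_0^tg_i(X_s)\,dY_i(s).\tag{1}$$
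Here $M$ is a continuous local martingale with $M_0=0$ and $\langle M\rangle_t=\int_0^ta(X_s)\,ds$. Each $Y_i$ starts at $0$, is nondecreasing, and increases only when $\phi_i(X)=0$.

**Theorem.** *Assume (H1)–(H3). For every bounded open $U$ and every $x\in G$ there is a solution from $x$ stopped on leaving $U$, and the law of $X$ is unique. Consequently (1) has a solution up to a possible explosion time, which is unique in law and strong Markov.*

There is no explosion if $G$ is compact. The main new assertion is uniqueness. Here are two special cases.

**Corollary A.** *In $\mathbb R_+^d$, the equation $dX=b(X)dt+\sigma(X)dB+R(X)dY$ is well posed in law up to explosion, provided $b$ is Borel and locally bounded, $\sigma$ is continuous and invertible, and $R$ is locally Hölder and completely-$\mathcal S$ at each boundary point.*

Indeed, the transpose of a completely-$\mathcal S$ matrix is completely-$\mathcal S$ [RW].

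**Corollary B.** *In $\mathbb R^d$, the martingale problem is well posed for bounded $a,b$ satisfying (H3), for any finite family of $C^1$ functions $\phi_j$ having $0$ as a regular value. This includes every bounded, uniformly elliptic $a$ that is uniformly continuous on the interior of each cell of a finite polyhedral partition.*

For the last statement, take all hyperplanes that bound cells. The values of $a$ on them are irrelevant by Lemma 2. Corollary B covers rank-based systems with bounded, continuous, positive state-dependent volatilities, with no restriction on multiple collisions.

Pathwise uniqueness can fail even for constant data in a quadrant [BB]. Some restriction on tangent walls is needed, since two walls that coincide on a patch may offer a choice of reflection direction. We do not treat cusps, nonpolyhedral tangent cones or degenerate $a$, which some of the cited papers allow.

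### 1.3 The idea

The key idea of [C, CK2], which goes back to [BP], is to observe the process on nested spheres around a singular point and kill it when it returns to that point. The resulting killed chain, conditioned to survive, forgets its starting point.

We apply this to cylinders around an edge of the problem with frozen coefficients. Suppose the probability of escaping from distance $r$ is of order $r^\alpha$. The geometric rate of forgetting gives a Liouville theorem up to some growth exponent $\beta>\alpha$. The strict inequality survives when the coefficients are unfrozen. A solution makes $O(r^{-\alpha'})$ excursions of size $r$ from the edge on average, for some $\alpha'<\beta$. Each contributes an error $O(r^\beta)$ to the expectation of a suitable value function. So the total error tends to zero.

## 2. Preliminaries

Stopping times are those of the natural filtration of $X$. We say that *uniqueness holds in $U$* if, for each starting point and each bounded open subset of $U$, the law of $X$ stopped on leaving that subset is unique.

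### 2.1 Standard tools

Let $a$ be bounded, Borel and uniformly elliptic. We use three facts about driftless diffusions with matrix $a$.

* They exist, and can be chosen measurably in the starting point [Kr1, §2.6], [B, Ch. VI].
* *Tube estimate* [B, §I.8]. Such a process follows a line segment of length at most $3$ to within $\varepsilon$ with probability at least $c(\varepsilon)>0$.
* *Krylov–Safonov estimate* [KS], [B, §V.7]. Started in $B(y,r)$, it hits a given compact $F\subset B(y,r)$ with $|F|\ge|B(y,r)|/3$ before leaving $B(y,2r)$ with probability at least $c>0$.

The constants depend on $a$ only through the dimension and the ellipticity bounds.

The laws of solutions $(X,Y)$ are described by Borel path conditions and countably many martingale identities. They therefore form a set with Borel graph over the starting point, stable under conditioning and pasting at stopping times [SV, §6.1], [ET]. We use this throughout. Together with existence, it gives the usual localization principle [SV, §6.6]: uniqueness holds in $U$ if and only if it holds near each point of $G\cap U$.

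### 2.2 Models

A *model* is a set of data satisfying (H1)–(H3) with $\phi_i(z)=n_i\cdot z$ linear, $g_i$ and $a_s$ constant, and $b=0$. We write $K$ for its state space and $Z$ for its solutions. Set
$$L=\{z:n_i\cdot z=0\ \ \forall i\in\mathsf I\},\qquad k=\dim L^\perp,\qquad\rho(z)=|\pi z|,$$
where $\pi$ is the orthogonal projection onto $L^\perp$. A model is invariant under Brownian scaling and under translations by $L$. By (H2), the convex cone $K$ has nonempty interior.

The *model frozen at $x_0\in G$* has index set $I(x_0)$ and data $n_i(x_0)$, $g_i(x_0)$, $a_s(x_0)$. The signs of the other interfaces are fixed at their values at $x_0$. It satisfies (H2): for $z\in K$ and $z'\in K(z)$, the set $\{i\in W(z):n_i\cdot z'=0\}$ equals $W(z+\varepsilon z')$ for small $\varepsilon>0$.

If $W(x_0)\ne\emptyset$, (H2) gives a vector
$$e=\sum_{i\in W(x_0)}c_in_i(x_0),\quad c_i>0,\qquad\text{with } e\cdot g_j\ge1\text{ near }x_0\text{ for all } j\in W(x_0).$$
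If $W(x_0)=\emptyset$, let $e$ be any unit vector, chosen in $L^\perp$ when $k\ge1$.

The next lemma is a version of the oscillation inequality of [DW, W]. The proof follows their induction.

**Lemma 1.** *For each model there are $\varepsilon_0,C>0$ with the following property. Let $x,w,y_i$ be continuous on $[0,T]$, with $y_i$ nondecreasing from $0$, and let*
$$x=w+\sum_{i\in\mathsf W}\int_0^\cdot\tilde g_i\,dy_i,\qquad|\tilde g_i-g_i|\le\varepsilon_0 .$$
*Suppose that $\delta\ge0$, that $n_i\cdot x\ge-\delta$ for $i\in\mathsf W$, and that $y_i$ increases only when $n_i\cdot x\le\delta$. Then*
$$\operatorname{osc}x+\sum_iy_i(T)\le C(\operatorname{osc}w+\delta).$$

*Proof.* It suffices to treat $\tilde g_i=g_i$. In general, add $\sum\int(\tilde g_i-g_i)dy_i$ to $w$ and absorb the resulting term. We may assume $\omega=\operatorname{osc}w+\delta>0$.

We use induction on $|\mathsf W|$, the empty case being trivial. Let $V$ be the span of the wall normals and $\bar x$ the projection of $x$ onto $V$. A unit vector $z\in K\cap V$ has $W(z)\ne\mathsf W$. By compactness there is therefore $\kappa>0$ with the following property. For each unit $p\in V$ with $\min_{i\in\mathsf W} n_i\cdot p\ge-\kappa$, there is $z\in K$ with $W(z)\neq\mathsf W$ such that $n_i\cdot q>\kappa$ whenever $i\in\mathsf W\setminus W(z)$ and $|q-p|\le\kappa$.

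Let $m\ge1/\kappa$, and let $s$ be the first time, if any, that $|\bar x|\ge m\omega$. Take $p=\bar x(s)/|\bar x(s)|$. While $|\bar x-\bar x(s)|\le\kappa|\bar x(s)|$, only walls in $W(z)$ act. By induction, $x$ moves by at most $C'\omega$ during that time. If we choose $m>C'/\kappa$, that time lasts until $T$.

Thus $\operatorname{osc}\bar x\le(2m+C')\omega$. Taking the scalar product of the equation with $e\in V$ bounds $\sum y_i(T)$, and hence $\operatorname{osc}x$. ∎

In particular, solutions of a model do not explode, and
$$\mathbb E\sup_{t\le\sigma}|Z_t-Z_0|^2+\mathbb E|Y_\sigma|^2\le C\,\mathbb E\sigma .\tag{2}$$

Now let $b=0$. Suppose that up to time $\sigma$ a solution stays in a region where $e\cdot g_j\ge1$ for all walls that act, and that $e\cdot X$ stays in an interval $[l,l+r]$. Itô's formula for $(e\cdot X-l)^2$ and for $e\cdot X$ gives
$$\mathbb E\sigma\le Cr^2,\qquad\mathbb E|Y_\sigma|\le Cr.\tag{3}$$
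Up to constants, this applies to balls of radius $r$ near $x_0$. In a model it also applies to the cylinders $\{\rho<r\}$.

### 2.3 Occupation times and existence

**Lemma 2.** *Let $X=X_0+M+V$ be a continuous semimartingale, with $V$ of finite variation and $c\,\mathrm{Id}\,dt\le d\langle M\rangle\le C\,\mathrm{Id}\,dt$. If $\phi\in C^1$, then $X$ spends zero time in $H=\{\phi=0,\ \nabla\phi\ne0\}$.*

*Proof.* For almost every $t$, $V$ is almost surely differentiable at $t$. For such $t$, on $\{X_t\in H\}$,
$$\phi(X_{t+h})=\nabla\phi(X_t)\cdot(M_{t+h}-M_t)+o_P(\sqrt h).$$
By the Paley–Zygmund inequality, the first term has modulus at least $c'|\nabla\phi(X_t)|\sqrt h$ with conditional probability at least $c'>0$. Hence
$$\limsup_{h\downarrow0}\mathbb P(X_t\in H,\ X_{t+h}\in H)\le(1-c')\,\mathbb P(X_t\in H).$$
Integrate over $[0,T]$, using Fatou's lemma and the continuity of translations in $L^1$. The number $\mu=\mathbb E\int_0^T1_H(X_t)dt$ then satisfies $\mu\le(1-c')\mu$, so $\mu=0$. ∎

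The lemma applies to stopped solutions, after continuing them by an independent Brownian motion. It follows that, up to $\tau_U$,
$$M=\int1_{\{W(X)=\emptyset\}}\,(dX-b(X)\,dt).$$
So the law of $X$ determines the law of $(X,M)$. Since $a^{-1}b$ is bounded on bounded sets, Girsanov's theorem reduces both existence and uniqueness to the driftless case. **From now on $b=0$.**

**Lemma 3.** *Solutions stopped on leaving a bounded open set $U$ exist.*

*Proof.* Let $O\supset\bar U$ be an open ball. For each $n$, cover the compact set $\{x\in G\cap\bar O:W(x)\ne\emptyset\}$ by finitely many balls $B(p,r_p)$ centred in it, with $r_p\le1/n$. By (H2), we can choose these balls and numbers $c_j^p>0$ so that, for $x,x'\in\bar B(p,2r_p)$,
$$\phi_i(x)>0\quad(i\in\mathsf W\setminus W(p)),\qquad n_i(x')\cdot\sum_{j\in W(p)}c_j^pg_j(x)>0\quad(i\in W(p)).$$

Let $X^n$ diffuse with matrix $a$ until it hits a wall, say at $x\in B(p,r_p)$. Then let it jump by $\varepsilon_n\sum_jc_j^pg_j(x)$, add $\varepsilon_nc_j^p$ to $Y_j^n$, and repeat. For small $\varepsilon_n$, each jump segment lies in $G\cap B(p,2r_p)$ and ends at a distance from the walls that is bounded below for fixed $n$. So jumps do not accumulate. After $\tau_O$, keep $Y^n$ constant and let $X^n$ move as a Brownian motion. The martingale parts $M^n$ have uniformly elliptic, uniformly Lipschitz brackets, so they are tight.

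We claim that for each $\eta>0$ there is $\eta'>0$ such that, for large $n$ and on any time interval, $\operatorname{osc}M^n\le\eta'$ implies $\operatorname{osc}(X^n,Y^n)\le\eta$. Only intervals before $\tau_O$ matter. If the claim fails, there are offending paths and intervals with $n\to\infty$, $\operatorname{osc}M^n\to0$, and initial positions converging to some $q\in G$.

Fill in the jumps linearly. Apply Lemma 1, for the model frozen at $q$, until the path leaves $B(q,r)$. We may take $\delta=o(r)+o_n(1)$. For small $r$ and large $n$ the path therefore cannot leave this ball, and $\operatorname{osc}(X^n,Y^n)\le o(r)+o_n(1)$. This contradiction proves the claim.

Hence $(X^n,Y^n,M^n,\langle M^n\rangle)$ is tight, with continuous limits. Take an almost surely convergent version of a subsequence. The limit $M$ is a martingale whose bracket is $\lim\langle M^n\rangle$, and so is uniformly elliptic. Convergence of Stieltjes integrals gives (1) and the support condition on $Y$. By Lemma 2, $X$ spends no time on the interfaces before $\tau_U$. Dominated convergence now gives $\langle M\rangle=\int a(X)ds$ up to $\tau_U$. ∎

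## 3. Blow-ups

Fix $x_0\in G$ and its frozen model. A *blow-up sequence* consists of points $p_n\to x_0$ with $I(p_n)=I(x_0)$ and radii $r_n\to0$. Put $G_n=(G-p_n)/r_n$. For $i\in I(x_0)$,
$$\phi_i(p_n+r_nz)/r_n\to n_i(x_0)\cdot z\quad\text{locally uniformly in }z.\tag{4}$$
So limits of points of $G_n$ lie in $K$, and each compact subset of the interior of $K$ eventually lies in $G_n$, away from its walls.

A *rescaled solution* is $Z^n_t=(X_{r_n^2t}-p_n)/r_n$, where $X$ is any solution stopped on leaving a fixed neighbourhood of $x_0$.

**Lemma 4.** *Rescaled solutions with $Z_0^n\to z$ are tight, and each limit point solves the frozen model from $z$.*

*Proof.* Let $R_n\to\infty$ slowly. By (4), Lemma 1 applies with $\delta_n\to0$ until $Z^n$ leaves $B(0,R_n)$. This gives tightness, also of the rescaled pushing processes, and shows that these exit times tend to infinity in probability. Identify the limit as in Lemma 3. For the bracket, note that $a(p_n+r_nz_n)$ converges to the frozen matrix at $z'$ whenever $z_n\to z'$ and $z'$ lies on no frozen interface. ∎

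The next lemma assumes no uniqueness. Fix a ball $B_0=B(\xi,\kappa)$ with $B(\xi,3\kappa)\subset K\cap B(0,1/2)$.

**Lemma 5.** *There is $c_0\in(0,1)$ with the following property. Let $z\in K$ and $r>0$, and let $F\subset z+rB_0$ be compact with $|F|\ge|rB_0|/3$. Every model solution started in $K\cap\bar B(z,r)$ hits $F$ before leaving $B(z,3r)$ with probability at least $c_0$. The same holds for rescaled solutions started in $G_n\cap\bar B(z,r)$, once $n\ge n_0(z,r)$.*

*Proof.* In the model, scale to $r=1$. By (2), Tanaka's formula and the occupation formula, the expected time in $[0,t]$ spent within $\varepsilon$ of a wall is at most $C\varepsilon\sqrt t$. Choose $t$ so that $\mathbb P(\sup_{s\le t}|Z_s-Z_0|\ge1)\le1/4$. Then choose $\varepsilon\le\kappa$ with $C\varepsilon/\sqrt t\le1/4$.

With probability at least $1/2$, the process reaches a point $y$ with $B(y,\varepsilon)\subset K$ before leaving $B(z,2)$. By convexity, the $\varepsilon$-tube around the segment $[y,z+\xi]$ lies in $K\cap B(z,3)$. By the tube estimate, $Z$ enters $z+B_0$ before leaving $B(z,3)$ with probability bounded below.

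This event is open in path space. Lemma 4 and a subsequence argument therefore give half the same bound for rescaled solutions with $n$ large, uniformly in the starting point and the solution. In both cases, finish with the Krylov–Safonov estimate in $B(z+r\xi,2\kappa r)$. ∎

Here is the usual consequence. Balls are intersected with the state space. Let $h$ be bounded and universally measurable on $\bar B(z,3r)$. Suppose that from each $y\in\bar B(z,r)$ *some* solution covered by Lemma 5 satisfies $|\mathbb Eh(Z_\sigma)-h(y)|\le\varepsilon$ for all $\sigma\le\tau_{B(z,3r)}$. Then
$$\operatorname*{osc}_{\bar B(z,r)}h\le(1-c_0)\operatorname*{osc}_{\bar B(z,3r)}h+2\varepsilon.\tag{5}$$
Indeed, let $m$ be a median of $h$ on $z+rB_0$. Lemma 5, applied to compact subsets of $\{h\ge m\}$ and $\{h\le m\}$, gives
$$c_0m+(1-c_0)\inf h-\varepsilon\le h(y)\le c_0m+(1-c_0)\sup h+\varepsilon.$$

Call $v:K\to\mathbb R$ *harmonic* if it is continuous and, from each starting point, some model solution makes $v(Z)$ a local martingale.

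**Lemma 6.** *Along a blow-up sequence, let $v_n$ be universally measurable functions on $G_n$ with $\limsup_n\sup_{G_n\cap\bar B(0,R)}|v_n|<\infty$ for each $R$. Suppose that from each $z\in G_n$ there is a rescaled solution such that, for all $R>|z|$,*
$$|\mathbb Ev_n(Z^n_\sigma)-v_n(z)|\le\varepsilon_n(R)\quad\text{for all }\sigma\le\tau_{B(0,R)},$$
*where $\varepsilon_n(R)\to0$ for each $R$. Then there are a subsequence and a harmonic $v$ such that $v_n(z_n)\to v(z)$ whenever $G_n\ni z_n\to z$.*

*Proof.* By (5), $\omega(z,r)=\limsup_n\operatorname{osc}_{G_n\cap\bar B(z,r)}v_n$ satisfies $\omega(z,r)\le(1-c_0)\omega(z,3r)$. So $\omega(z,r)\to0$ as $r\to0$, for every $z\in K$. A diagonal argument on a countable dense subset of the interior of $K$ gives a continuous $v$ and the stated convergence.

Given $z\in K$, take $z_n\to z$ and a limit point $Z$ of the chosen solutions. Write $\tau=\tau_{B(0,R)}$. For $s<t$ and an event $A$ determined by time $s$, compare the stopping times $t\wedge\tau$ and $(s1_A+t1_{A^c})\wedge\tau$. This gives
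$$\big|\mathbb E\big[(v_n(Z^n_{t\wedge\tau})-v_n(Z^n_{s\wedge\tau}))1_A\big]\big|\le2\varepsilon_n(R).$$
The same bound follows with $1_A$ replaced by a continuous $[0,1]$-valued functional of the path up to time $s$. For all but countably many $R$, $\tau$ is almost surely continuous at the limit path. So $v(Z_{\cdot\wedge\tau})$ is a martingale for these $R$. ∎

## 4. The killed chain and a Liouville theorem

Fix a model with $k\ge1$ **for which uniqueness holds in $\mathbb R^d\setminus L$**. Let $T_r=\inf\{t:\rho(Z_t)=r\}$. The process stopped at $T_0$ has a unique law. It is therefore strong Markov and inherits the invariances of the model.

If $k=1$, then $\rho(Z)$ is a martingale before $T_0$. Thus $\mathbb P_z(T_R<T_0)=1/R$ for $\rho(z)=1<R$, and we set $\alpha=1$.

If $k\ge2$, the set $\Sigma=\{z\in K\cap L^\perp:|z|=1\}$ is compact and connected. Define a killed Markov kernel on it by
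$$Q(z,A)=\mathbb P_z\big(T_4<T_0,\ \pi Z_{T_4}/4\in A\big).$$

**Lemma 7.** *If $k\ge2$, there are $\alpha\in[0,1)$, $\theta\in(0,1)$ and $C$ such that, for all $n$ and all bounded Borel $F$ on $\Sigma$,*
$$C^{-1}4^{-n\alpha}\le Q^n1\le C4^{-n\alpha},\qquad\operatorname{osc}\frac{Q^nF}{Q^n1}\le\theta^n\operatorname{osc}F.\tag{6}$$

*Proof.* *Step 1: a lower bound.* Let $\Phi(z)=\rho(z)+C_1e\cdot z$, where $C_1=\max_i|g_i|$, and $C_1=0$ if there are no walls. On $K\setminus L$,
$$\rho\le\Phi\le C\rho,\qquad|\nabla\Phi|\le C,\qquad\nabla\Phi\cdot g_i\ge0,\qquad\operatorname{tr}(aD^2\Phi)\ge c(k-1)/\rho.$$
For small $\varepsilon>0$, Itô's formula shows that $\Phi(Z)^{1-\varepsilon}$ is a submartingale up to $T_0\wedge T_R$. Hence $Q^n1\ge c\,4^{-n(1-\varepsilon)}$.

*Step 2: a Harnack inequality.* We show that for some $c_1\in(0,1)$,
$$Q(z,\cdot)\ge c_1Q(z',\cdot)\qquad(z,z'\in\Sigma).\tag{7}$$
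This is the standard passage from a hitting estimate to a Harnack inequality. Fix $A$. Define $h$ on $K\cap\{0<\rho<4\}$ as a positive multiple of the probability defining $Q(z,A)$. It is bounded and has the mean value property. Let $r_0=1/10$, and suppose $h(z_0)\le1$ at some $z_0\in\Sigma$.

For $z\in K\cap\bar B(z_0,2r_0)$ and $t\le2r_0$, Lemma 5 gives $\inf_{\bar B(z,t)}h\ge c_0\inf_{\bar B(z,t/2)}h$, because $z+tB_0\subset B(z,t/2)$. Therefore
$$\inf_{\bar B(z,t)}h\le Ct^{-q},$$
where $C,q>0$ depend only on the model.

Suppose $h(z)\ge H$ with $H$ large, and put $t=(2C/H)^{1/q}$. Then $\operatorname{osc}_{\bar B(z,t)}h\ge H/2$. Fix $j$ with $(1-c_0)^{-j}>4$. By (5), there is a point within $3^jt$ of $z$ where $h\ge2H$.

Start from $z\in \bar B(z_0,r_0)$ and iterate. The total displacement is at most $C'H^{-1/q}$, which is less than $r_0$ if $H\ge H_0$. The iteration then never stops, contradicting the boundedness of $h$. Thus $h\le H_0$ on $\bar B(z_0,r_0)$. By homogeneity, $Q(z,A)\le H_0Q(z_0,A)$ whenever $|z-z_0|\le r_0$. Chaining along $\Sigma$ gives (7).

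*Step 3: the reverse ergodic argument* (as in [CK2, §2]). Put $h_n=Q^n1$. By (7), $\inf h_n\ge c_1\sup h_n$. The sequence $\inf h_n$ is supermultiplicative and $\sup h_n$ is submultiplicative. Fekete's lemma gives $\alpha\ge0$ with $\inf h_n\le4^{-n\alpha}\le\sup h_n$ for all $n$. Step 1 gives $\alpha<1$.

The Markov kernels $P_j(z,dy)=Q(z,dy)h_{j-1}(y)/h_j(z)$ satisfy $P_j(z,\cdot)\ge c_1^2P_j(z',\cdot)$. So each contracts oscillations by the factor $\theta=1-c_1^2$. Finally, $Q^nF/h_n=P_n\cdots P_1F$. ∎

We call $\beta$ *admissible*, and define a space $\mathcal A$ of affine functions, as follows.

* If $k\ge2$, we require $\alpha<\beta<1$ and $4^{\beta-\alpha}\theta<1$. The space $\mathcal A$ consists of the constants.
* If $k=1$, we require $1<\beta<2$. By (H1) there is at most one wall. If there is one, with direction $g$, then $\mathcal A$ consists of the affine $A$ with $\nabla A\cdot g=0$. Otherwise it consists of all affine functions.

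**Lemma 8 (Liouville theorem).** *Let $\beta$ be admissible and let $v$ be harmonic with $|v(z)|\le C(1+|z|)^\beta$.*

*(a) If $v$ is invariant under translations by $L$, then $v\in\mathcal A$.*

*(b) If uniqueness holds for the model in all of $\mathbb R^d$, then $v\in\mathcal A$.*

*Proof.* (a) Let $k\ge2$ and normalize $v=0$ on $L$. Fix $r>0$. Some solution from $0$ satisfies $\mathbb Ev(Z_{T_r})=0$. Since $\Sigma$ is connected, $v$ vanishes somewhere on $r\Sigma$.

Put $F(z)=v(4^nrz)$. Optional stopping at $T_0\wedge T_{4^nr}$ gives $v(rz)=Q^nF(z)$ on $\Sigma$. In particular $Q^nF/Q^n1$ has a zero. By (6),
$$|v(rz)|\le Q^n1(z)\,\theta^n\operatorname{osc}F\le C_r(4^{\beta-\alpha}\theta)^n\to0.$$

If $k=1$, then $v$ is a function of one coordinate. With a wall, $v(0)=\mathbb E_0v(Z_{T_r})$ for all $r$, so $v$ is constant. Without a wall, the coordinate is a martingale that leaves every bounded interval, so $v$ is affine.

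(b) By uniqueness and translation invariance, $\Delta_\ell v=v(\cdot+\ell)-v$ is harmonic for $\ell\in L$. Iterating (5) gives $\nu>0$ such that every harmonic $w$ satisfies
$$|\Delta_\ell w(z)|\le C(|\ell|/R)^\nu\sup_{K\cap\bar B(z,R)}|w|\qquad(R\ge|\ell|).$$
Suppose $w$ grows with exponent $\mu$. Then $\Delta_\ell w$ vanishes if $\mu<\nu$, and otherwise grows with exponent $\mu-\nu$. Hence $\Delta_\ell^mv=0$ for some $m$. So $j\mapsto v(z+j\ell)$ is a polynomial on $\mathbb Z$, of degree at most $\beta$.

If $k\ge2$, this polynomial is constant and (a) applies.

If $k=1$, then $v$ is continuous and midpoint-affine, hence affine, on each translate of $L$. So $\Delta_\ell v$ is $L$-invariant and harmonic, and by (a) it is affine. For a unit vector $n\in L^\perp$,
$$\Delta_\ell v(tn)=t^{-1}\big(v(tn+t\ell)-v(tn)\big)=O(t^{\beta-1})\qquad(t\to\infty).$$
Thus $\Delta_\ell v$ is a constant, depending linearly on $\ell$. Extend this linear function on $L$ to a linear $A\in\mathcal A$. This is possible in the wall case because $g\notin L$. Now apply (a) to $v-A$. ∎

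## 5. Proof of uniqueness

We prove the following by induction on $N$.

$(\mathrm U_N)$: *For all data satisfying (H1)–(H3), uniqueness holds in every open $U$ such that $|I(x)|\le N$ on $G\cap U$.*

Statement $(\mathrm U_0)$ is the Stroock–Varadhan theorem with localization. Let $N\ge1$ and assume $(\mathrm U_{N-1})$. Every model with $N$ indices then has uniqueness off $L$, so Section 4 applies to it.

Models with $k=1$ have uniqueness everywhere. With a wall, $a$ is constant on the open half-space, and the one-dimensional Skorokhod formula gives the solution. Without a wall, $a$ is constant on two half-spaces, and [BP] applies.

We now run one argument twice, in this order.

**Case M (models).** The data form a model with $N$ indices and $k\ge2$. Take $U=\{\rho<R\}$, with $R$ arbitrary, and $\Gamma=L$.

**Case V (variable data).** Uniqueness is already known for all models with $N$ indices. Take for $U$ a ball centred at a point $x_*$ with $|I(x_*)|=N$. Choose it so small that (3) applies and no other $\phi_i$ vanishes on $\bar U$. Put $\Gamma=\{x\in U:I(x)=I(x_*)\}$.

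In both cases uniqueness holds in $U\setminus\Gamma$. By localization, $(\mathrm U_N)$ follows once we prove uniqueness in $U$ in both cases. No regularity of the relatively closed set $\Gamma$ is needed.

### 5.1 The value function

Fix a bounded Lipschitz $f\ge0$. For $x\in G\cap U$ define
$$u(x)=\inf\mathbb E\int_0^{\tau_U}f(X_t)\,dt,\qquad\Psi_t=u(X_t)+\int_0^tf(X_s)\,ds.$$
The infimum is over all solutions from $x$, and we set $u=0$ off $U$. By (3), $u$ is bounded. By [BS, Props. 7.47 and 7.50], $u$ is universally measurable and has universally measurable $\varepsilon$-optimal selectors.

For every solution from $x$ and every stopping time $\sigma\le\tau_U$,
$$u(x)\le\mathbb E\Psi_\sigma\le\mathbb E\int_0^{\tau_U}f(X_t)\,dt.\tag{8}$$
The first inequality follows by pasting almost optimal solutions at $\sigma$. The second follows by conditioning. We use two consequences.

* An $\varepsilon$-optimal solution satisfies $|\mathbb E\Psi_\sigma-u(x)|\le\varepsilon$ for all $\sigma\le\tau_U$.
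* If $\sigma\le\tau_{U\setminus\Gamma}$, then $\mathbb E\Psi_\sigma$ is the same for all solutions. Hence
$$\mathbb E\Psi_\sigma=u(x)\quad\text{for every solution and every }\sigma\le\tau_{U\setminus\Gamma}.\tag{9}$$

We will extend (9) across $\Gamma$.

Fix any $x_0\in\Gamma$. From now on $K,L,k,\rho,\alpha$ refer to the model frozen at $x_0$. Let $\gamma\in(0,1]$ be a Hölder exponent of the $g_i$ near $x_0$. Fix an admissible $\beta<1+\gamma$ and a number $\alpha'\in(\alpha,\beta)$.

### 5.2 The error in one excursion

**Proposition 9.** *There are $r_0,C>0$ such that for $p\in\Gamma\cap B(x_0,r_0)$ and $r\le r_0$, every solution from $p$ satisfies*
$$|\mathbb E\Psi_\sigma-u(p)|\le Cr^\beta\qquad\text{for all }\sigma\le\tau_{B(p,r)}.$$

*Proof.* We use a blow-up argument of the kind found in [Si, Se]. Choose $r_1$ so that, for $p\in\Gamma\cap B(x_0,r_1)$ and $r\le r_1$, we have $\bar B(p,r)\subset U$ and $G\cap B(p,r)$ contains a ball of radius $cr$.

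Define $\mathcal A_p$ like $\mathcal A$, but with $g(p)$ in place of $g(x_0)$ when $k=1$ and there is a wall. Let
$$D(p,r)=\min_{A\in\mathcal A_p}\ \sup_{G\cap\bar B(p,r)}|u-A|,$$
and let $A_{p,r}$ be a minimizer.

We record two estimates. First, suppose $\Theta\ge1$ and $D(p,s)\le\Theta s^\beta$ for all $s\in[r,r_1]$. Then
$$|\nabla A_{p,r}|\le C\Theta,\qquad\sup_{G\cap\bar B(p,s)}|u-A_{p,r}|\le C\Theta s^\beta\quad(r\le s\le r_1).\tag{10}$$
Indeed, minimizers at two scales in $[s/2,s]\cap[r,r_1]$ differ by at most $C\Theta s^\beta$ at $p$. Their gradients differ by at most $C\Theta s^{\beta-1}$. Sum over dyadic scales, noting that either the gradients vanish or $\beta>1$. At scale $r_1$ the gradient is bounded because $u$ is bounded.

Second, let $A\in\mathcal A_p$. For any solution from $y\in B(p,s)$ and any $\sigma\le\tau_{B(p,s)}$, (1) and (3) give
$$|\mathbb EA(X_\sigma)-A(y)|\le C|\nabla A|\,s^{1+\gamma}.\tag{11}$$
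The only possible contribution is $\mathbb E\int_0^\sigma\nabla A\cdot(g(X)-g(p))\,dY$.

We claim that $D(p,r)\le Cr^\beta$ for all $r\le r_1$ and all $p\in\Gamma$ close enough to $x_0$. With (3), (10) and (11), this proves the proposition.

If the claim fails, there are $p_n\to x_0$ in $\Gamma$ and $s_n\le r_1$ with $s_n^{-\beta}D(p_n,s_n)\to\infty$. Choose $r_n\in[s_n,r_1]$ with
$$\Theta_n:=r_n^{-\beta}D(p_n,r_n)\ge\tfrac12\sup_{s_n\le s\le r_1}s^{-\beta}D(p_n,s).$$
Then $\Theta_n\to\infty$, and $r_n\to0$ because $u$ is bounded. Define on $G_n$
$$v_n(z)=\frac{(u-A_{p_n,r_n})(p_n+r_nz)}{\Theta_nr_n^\beta}.$$
By construction,
$$\min_{A\in\mathcal A_{p_n}}\ \sup_{G_n\cap\bar B(0,1)}|v_n-A|=1.\tag{12}$$
By (10), $|v_n(z)|\le C(1+|z|)^\beta$ for $|z|\le r_1/r_n$.

From each starting point take an $r_n^2$-optimal solution. By (3), (8), (10) and (11), the hypothesis of Lemma 6 holds, for large $n$, with
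$$\varepsilon_n(R)=C\,\frac{r_n^2+(Rr_n)^2+\Theta_n(Rr_n)^{1+\gamma}}{\Theta_nr_n^\beta}\to0.$$
So a subsequence converges to a harmonic $v$ of growth $\beta$.

In Case V, Lemma 8(b) gives $v\in\mathcal A$.

In Case M, translation by $\ell\in L$ preserves $U$ and maps solutions to solutions. Since $f$ is Lipschitz, (3) gives $|u(x+\ell)-u(x)|\le C|\ell|$. Here $\beta<1$ and $A_{p_n,r_n}$ is constant, so
$$|v_n(z+\ell)-v_n(z)|\le C|\ell|\,r_n^{1-\beta}/\Theta_n\to0.$$
Lemma 8(a) now gives $v\in\mathcal A$.

In either case $v$ is a locally uniform limit of elements of $\mathcal A_{p_n}$. This contradicts (12). ∎

### 5.3 The number of excursions

**Proposition 10.** *After decreasing $r_0$, there is $c>0$ with the following property. For $p\in\Gamma\cap B(x_0,r_0)$ and $r\le r_0$, every solution from $p$ has probability at least $cr^{\alpha'}$ of not visiting $\Gamma$ at any time $t$ with $\tau_{B(p,r)}\le t\le\tau_{B(x_0,r_0)}$.*

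*Proof.* By Section 4, we can choose a power $\Lambda\ge4$ of $4$ such that, in the frozen model,
$$\mathbb P_z(T_{4\Lambda}<T_0)\ge3\Lambda^{-\alpha'}\qquad\text{when }\rho(z)=1.$$
By (2) and (3), we can then choose $m>1$ such that every model solution started in $\{\rho\le1\}$ satisfies
$$\mathbb P\Big(\sup_{t\le T_{4\Lambda}}|Z_t-Z_0|\ge m\Big)\le\Lambda^{-\alpha'}\le\tfrac13.$$
Put $\Sigma(p,s)=\{x\in G:\rho(x-p)=s,\ |x-p|\le ms\}$. We claim there is $r_2>0$ such that, for $p\in\Gamma\cap B(x_0,r_2)$ and $s\le r_2$:

1. Every solution from $p$ hits $\Sigma(p,s)$ before leaving $B(p,ms)$ with probability at least $1/2$.
2. Every solution from $\Sigma(p,s)$ hits $\Sigma(p,\Lambda s)$ before $\Gamma$ with probability at least $\Lambda^{-\alpha'}$.

Suppose statement 2 fails along $p_n\to x_0$ and $s_n\to0$. By Lemma 4, we may assume that the rescaled solutions converge almost surely to a model solution with $\rho(Z_0)=1$ and $|Z_0|\le m$. With probability at least $2\Lambda^{-\alpha'}$, the limit reaches $\{\rho=4\Lambda\}$ while staying in $\{\rho>0,\ |z|<2m\}$.

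Such a path segment has positive distance from $L$. By (4), on bounded sets $(\Gamma-p_n)/s_n$ lies within $o(1)$ of $L$. Since $2m<m\Lambda$, the approximating paths realize the event in statement 2 for large $n$. Fatou's lemma gives a contradiction.

Statement 1 follows in the same way. A model solution from $0$ reaches $\{\rho=4\Lambda\}$ inside $B(0,m)$ with probability at least $2/3$.

Take $r_0\le r_2/2$ and $s=r/m$. Let $j$ be the least integer with $\Lambda^js>r_2$. Apply statement 1 once and statement 2 at the scales $s,\Lambda s,\dots,\Lambda^{j-1}s$. All steps succeed with probability at least $\frac12\Lambda^{-j\alpha'}\ge cr^{\alpha'}$.

On this event the process avoids $\Gamma$ from a time before $\tau_{B(p,r)}$ until it is farther than $r_2$ from $p$. By then it has left $B(x_0,r_0)$. ∎

### 5.4 Removing the singular set

Let $B=B(x_0,r_0)$. Take any solution from $x\in G\cap B$ and any stopping time $\sigma\le\tau_B$. We show that
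$$\mathbb E\Psi_\sigma=u(x).\tag{13}$$

For $r\le r_0$, put $S_0'=0$ and
$$S_j=\sigma\wedge\inf\{t\ge S'_{j-1}:X_t\in\Gamma\},\qquad S_j'=\sigma\wedge\inf\{t\ge S_j:|X_t-X_{S_j}|=r\}.$$
Since paths are continuous and $\sigma<\infty$, almost surely $S_j'=\sigma$ for large $j$. Conditioning at these times, and using (9), Proposition 9 and Proposition 10 in turn, we obtain
$$\mathbb E[\Psi_{S_j}-\Psi_{S'_{j-1}}]=0,$$
$$\big|\mathbb E[\Psi_{S'_j}-\Psi_{S_j}]\big|\le Cr^\beta\,\mathbb P(S_j<\sigma),$$
$$\mathbb P(S_{j+1}<\sigma)\le(1-cr^{\alpha'})\,\mathbb P(S_j<\sigma).$$
Sum over $j$, using the integrable bound $|\Psi_t|\le\|u\|_\infty+\|f\|_\infty\tau_U$. This gives
$$|\mathbb E\Psi_\sigma-u(x)|\le Cr^{\beta-\alpha'}.$$
Letting $r\to0$ proves (13).

### 5.5 Conclusion

By (9) and (13), each point of $G\cap U$ has a neighbourhood in which $\mathbb E\Psi_\sigma=u(X_0)$ for all solutions and all stopping times up to the exit time.

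Let $U'$ be open with compact closure in $U$. Choose a Lebesgue number for this cover of $G\cap\bar U'$, and stop successively on leaving balls of that radius. Finitely many steps reach $\tau_{U'}$ almost surely. By dominated convergence, every solution from $x\in G\cap U'$ satisfies
$$u(x)=\mathbb E\Psi_{\tau_{U'}}\ge\mathbb E\int_0^{\tau_{U'}}f(X_t)\,dt,$$
where we used $u\ge0$. Let $U'\uparrow U$ and recall that $u$ is an infimum. It follows that
$$\mathcal Gf(x):=\mathbb E\int_0^{\tau_U}f(X_t)\,dt$$
is the same for all solutions from $x$.

This extends from nonnegative Lipschitz $f$ to all bounded universally measurable $f$. By (3), $\mathcal G$ is a bounded operator in the supremum norm. Repeated conditioning gives, for every solution,
$$\mathbb E\int_0^{\tau_U}\frac{t^n}{n!}f(X_t)\,dt=\mathcal G^{n+1}f(x).$$
So the Laplace transform of $t\mapsto\mathbb E[f(X_t);\,t<\tau_U]$ is determined for $0<\lambda<\|\mathcal G\|^{-1}$. For continuous $f$ this function is right-continuous, so it is itself determined.

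Conditioning now determines all finite-dimensional distributions of the process killed at $\tau_U$. Path continuity then determines the law of the stopped process. This proves uniqueness in $U$, first in Case M and then in Case V, and completes the induction.

Taking $N=|\mathsf I|$ gives the uniqueness asserted in the Theorem, and Lemma 3 gives existence. The stopped laws are consistent, so they define the solution up to explosion. The strong Markov property follows from uniqueness and stability under conditioning, as in [SV, §6.2]. ∎
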